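\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Rq}{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Optimal rate and Donsker's theorem for Lévy matrices]{Optimal rate of convergence and Donsker's theorem for the spectral distribution of Lévy matrices}
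\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of convergence of the spectral distribution of an $N\times N$ symmetric matrix with independent symmetric $\alpha$-stable entries, for every $\alpha\in(0,2)$. The Kolmogorov distance to the limit is of exact order $N^{-1/2}$, and the rescaled difference of the distribution functions converges in law, uniformly on the real line, to a continuous Gaussian process. The expected distribution function converges at the faster rate $N^{-1+\eps}$. As an application, we obtain central limit theorems for individual eigenvalues and for test functions of bounded variation. The proof uses Itô's formula for a resolvent damped by independent stable subordinators, together with a weighted Ward inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let us consider, for some $\alpha\in(0,2)$, i.i.d.\ real random variables $(X_{ij})_{1\le i\le j}$ such that
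\[
\E e^{itX_{11}}=e^{-\sigma|t|^\alpha},\qquad \sigma:=\frac{\pi}{2\sin(\pi\alpha/2)\Gamma(\alpha)}.
\]
With this normalization, $\P(|X_{11}|>t)\sim t^{-\alpha}$. The Lévy matrix $H$ is the $N\times N$ symmetric matrix with entries $H_{ij}=H_{ji}=N^{-1/\alpha}X_{ij}$. Its eigenvalues are $\lambda_1\le\dots\le\lambda_N$, and we set, for $E\in\R$ and $\Im z>0$,
\[
\mu_N:=\frac1N\sum_{k=1}^N\delta_{\lambda_k},\qquad F_N(E):=\mu_N((-\infty,E]),\qquad m_N(z):=\frac1N\tr(H-z)^{-1}.
\]
These matrices were introduced by Cizeau and Bouchaud \cite{CB}. Ben Arous and Guionnet \cite{BAG} proved that $\mu_N$ converges to a deterministic symmetric probability measure $\mu_\alpha$ (see also \cite{BDG,BCC}). We write $F_\alpha$ for its distribution function and $m_\alpha$ for its Stieltjes transform.

The subject of this paper is the speed of this convergence. For Wigner matrices with light tails, it is well understood. The Kolmogorov distance to the semicircle law is $N^{-1+o(1)}$ by the work of Erdős, Yau and Yin \cite{EYY}, and it is $O(N^{-1})$ for the expected spectral distribution by that of Götze and Tikhomirov \cite{GT}.

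For Lévy matrices, the question was studied by Bordenave and Guionnet \cite{BG13}. On compact sets avoiding a finite exceptional set of energies, they show that $\mu_N$ is close to $\mu_\alpha$ on intervals of length of order $N^{-\rho}(\log N)^2$. Here $\rho=\alpha/(2+3\alpha)$ for $\alpha\le1$, $\rho=\alpha/(8-3\alpha)$ for $1<\alpha<8/5$, and $\rho=1/2$ for $\alpha\ge8/5$. Further local estimates were obtained at small energy in \cite{BG17}, and by Aggarwal, Lopatto and Yau \cite{ALY} in their proof of bulk universality for $\alpha>1$ or at small energy.

On the other hand, Benaych-Georges, Guionnet and Male \cite{BGM} proved that, at fixed non-real points,
\begin{equation}\label{defZ}
Z_N(z):=\sqrt N\,\big(m_N(z)-\E m_N(z)\big)
\end{equation}
is asymptotically Gaussian. This points to $N^{-1/2}$ as the true rate. However, their theorem concerns analytic test functions, and it is centered at the expectation and not at the limit. To our knowledge, the order of the Kolmogorov distance $\|F_N-F_\alpha\|_\infty$ has remained open for every $\alpha\in(0,2)$.

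We settle this problem in Theorem \ref{thmmain}, for every $\alpha\in(0,2)$ and with no exceptional energy. There is a continuous centered Gaussian process $\GG$ such that
\begin{equation}\label{intro1}
\sqrt N\,(F_N-F_\alpha)\longrightarrow\GG\quad\text{in law, for the uniform norm on }\R,
\end{equation}
and
\begin{equation}\label{intro2}
\lim_{N\to\infty}\sqrt N\;\E\|F_N-F_\alpha\|_\infty=\E\|\GG\|_\infty\in(0,\infty).
\end{equation}
The weak error is much smaller than this strong error. For every $\eps>0$, we have
\begin{equation}\label{intro3}
\|\E F_N-F_\alpha\|_\infty\le C_\eps N^{-1+\eps}.
\end{equation}
It follows that a bulk eigenvalue satisfies a central limit theorem on the scale $N^{-1/2}$ around the corresponding quantile of $\mu_\alpha$. For the Gaussian unitary ensemble, the scale found by Gustavsson \cite{Gus} is $\sqrt{\log N}/N$.

Let us explain the method. The Schur complement formula expresses a diagonal entry of the resolvent through a quadratic form $X^TRX$, where $X$ is a stable vector and $R$ is the resolvent of a minor. The limit equation is obtained by discarding the off-diagonal part of $R$. Bounding this part in absolute value, as in \cite{BG13}, costs a fractional power of $N$. This is too much for \eqref{intro3}, and for $\alpha\le1$ it is already too much for \eqref{intro1}.

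We write instead the Laplace transform of $X^TRX$ as the expectation of a functional of independent stable subordinators. Itô's formula gives an exact evolution equation for it, which we compare with the limit equation by Duhamel's formula, as in the weak error analysis of Talay and Tubaro \cite{TT}. The resulting error is \emph{quadratic} in the off-diagonal entries of $R$. It carries singular weights, so the usual Ward identity does not control it sharply. We prove a weighted Ward inequality, valid in expectation, by adding one row to the matrix.

The other ingredients have earlier sources. The fractional moment $Y$ below and the representation of stable vectors as Gaussian mixtures are used in \cite{BG13}. Our moment estimates through exchangeability are in the spirit of Chatterjee \cite{Cha} and of Götze, Naumov, Tikhomirov and Timushev \cite{GNTT}. The continuity argument in the spectral parameter goes back to Erdős, Schlein and Yau \cite{ESY}. The study of a self-consistent equation through holomorphic self-maps is classical in free probability \cite{BB,HRS}.

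Here is the plan of the paper. Section \ref{secIto} contains the estimate on stable quadratic forms, Theorem \ref{thmcavity}. In Section \ref{secStieltjes}, we deduce weak and strong error estimates for $m_N$ in Theorem \ref{thmstieltjes}. The main result, Theorem \ref{thmmain}, is stated and proved in Section \ref{secmain}. Appendix \ref{appA} deals with the limit equation, and Appendix \ref{appB} with the weighted Ward inequality.

\medskip
\noindent\textbf{Notations}
\begin{enumerate}
\item[-] $a:=\alpha/2\in(0,1)$ and $\kappa:=\Gamma(1-a)$. Complex powers are principal powers.
\item[-] For $z$ in the upper half-plane $\CC_+$, we write $z=E+i\eta$ and $\ell=\ell(z):=\max(1,|z|)$.
\item[-] $\DD_\eps:=\{z\in\CC_+:\ \eta\ge N^{-1+\eps}\ell\}$, for $\eps\in(0,1)$.
\item[-] $\KK:=\{w^a:\ \Re w\ge0\}$. This is a closed convex cone, on which $\Re x\ge\cos(\pi a/2)|x|$.
\item[-] $\|\cdot\|_p$ is the norm of $L^p(\P)$ for $p<\infty$, and $\|\cdot\|_\infty$ is the uniform norm on $\R$.
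\item[-] The constants $c,C>0$ may depend on $\alpha$ and on fixed exponents such as $\eps,\eps',p$, but never on $N$ or $z$. The integer $N$ is assumed to be large enough in terms of these parameters.
\item[-] A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$, uniformly in $z\in\DD_\eps$.
\end{enumerate}

\section{Itô's formula for the damped resolvent and stable quadratic forms}\label{secIto}

\subsection{Setting and statement of the estimate}

In Sections \ref{secIto} and \ref{secStieltjes}, we fix $\eps\in(0,1)$ and take $z\in\DD_\eps$. In order to treat all energies at once, we rescale by $\ell$ and set
\[
\zeta:=-\frac{iz}{\ell},\qquad \gamma:=\ell^{-\alpha},\qquad h:=\frac\gamma N,\qquad \nu:=\frac1{N\Re\zeta}=\frac{\ell}{N\eta}\in[N^{-1},N^{-\eps}].
\]
The entries of $\tilde H:=H/\ell$ have characteristic function $e^{-h\sigma|t|^\alpha}$, and
\begin{equation}\label{rescale}
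(\zeta+i\tilde H)^{-1}=-i\ell\,(H-z)^{-1}.
\end{equation}
We distinguish two cases, and choose in each a unit complex number $\omega$ with $|\arg\omega|\le\pi/4$.
\begin{enumerate}
\item[] \textbf{(C1)} If $|z|\le1$, then $\gamma=1$ and $|\zeta|\le1$. We take $\omega:=1$.
\item[] \textbf{(C2)} If $|z|>1$, then $|\zeta|=1$. We take $\omega:=e^{-\frac i2\arg\zeta}$, so that $\Re(\omega\zeta)\ge1/\sqrt2$.
\end{enumerate}
For $r\in\{a,1\}$, we define
\begin{equation}\label{defphi}
\varphi_r(x):=\frac1{\Gamma(r)}\int_{\omega\R_+}t^{r-1}e^{-t\zeta-\kappa t^ax}\,dt,\qquad \Phi(x):=\gamma\varphi_a(x).
\end{equation}
Since $\Re\zeta>0$, the ray may be replaced by $\R_+$. The following properties of the limit equation are proved in Appendix \ref{appA}.

\begin{Prop}\label{proplimit}
The map $\Phi$ has a unique fixed point $y$ in $\KK$. It is a uniformly continuous function of $(\gamma,\zeta)$, and $|y|\le C\sqrt\gamma$. There is $\delta>0$, depending only on $\alpha$, such that the following holds.
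\begin{enumerate}
\item On the disc $|x-y|\le4\delta$, the functions $\varphi_a,\varphi_1$ and their first two derivatives are bounded by $C$, and $|x-y|\le C|x-\Phi(x)|$. In particular $|1-\Phi'(y)|\ge c$. In case \textbf{(C1)}, we also have $\Re x\ge\delta$ on this disc.
\item We have $m_\alpha(z)=i\ell^{-1}\varphi_1(y)$, so that $|m_\alpha(z)|\le C/\ell$. The measure $\mu_\alpha$ has a continuous positive density $f_\alpha$.
\end{enumerate}
\end{Prop}

We fix this $\delta$ and set $K:=\sup_z|y|+4\delta$.

\begin{Def}
We denote by $\RR$ the set of matrices $R=(P+iB)^{-1}$ of size at most $N+1$, where $B$ is real symmetric and $P$ is diagonal with $\Re P_{jj}\ge\Re\zeta$. For $R\in\RR$, we set
\[
Y(R):=h\sum_jR_{jj}^a,\qquad \overline Y(R):=h\sum_j|R_{jj}|^a,\qquad w_{jk}:=\frac{|R_{jk}|^2}{|R_{jj}|},
\]
\[
\theta_j:=h\sum_kw_{jk}\big(|R_{kk}|+w_{jk}\big)^{a-1},\qquad \Theta(R):=\frac1N\sum_j\big(1+\gamma|R_{jj}|^a\big)\theta_j.
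\]
\end{Def}

Let $(S^j)_{j\ge0}$ be independent subordinators with $\E e^{-tS^j_u}=e^{-uh\sigma(4t)^a}$. They have no drift, and their Lévy measure is $hc_as^{-1-a}ds$ for some constant $c_a$. If $\xi$ is an independent standard Gaussian variable, then $(S^j_1/2)^{1/2}\xi$ has the law of an entry of $\tilde H$. Moreover,
\begin{equation}\label{LK}
c_a\int_0^\infty\big(1-(1+sw)^{-1/2}\big)\frac{ds}{s^{1+a}}=\kappa w^a,\qquad w\in\CC\setminus(-\infty,0].
\end{equation}
Indeed, for $w>0$ the left-hand side is $\sigma\E(2w\xi^2)^a$, which equals $\kappa w^a$ by the duplication formula, and both sides are holomorphic.

Given $R\in\RR$ of size $n$, we write $S_u:=\mathrm{diag}(S_u^1,\dots,S_u^n)$ and define the \emph{damped resolvent}
\[
R_u:=(R^{-1}+\omega S_u)^{-1}\in\RR,\qquad 0\le u\le U:=(\log N)^2.
\]
Let $X_0$ and the coordinates of $X\in\R^n$ be independent copies of an entry of $\tilde H$. The error we need to control is
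\[
\EE(R):=\max_{r\in\{a,1\}}\Big|\E\big(\zeta+iX_0+X^TRX\big)^{-r}-\varphi_r(Y(R))\Big|.
\]

\begin{Thm}[Stable quadratic forms]\label{thmcavity}
Let $R\in\RR$ be deterministic with $|Y(R)-y|\le3\delta$. Then $\EE(R)\le CN^{-c_0}$, where $c_0:=a\eps/4$. Moreover, for every $\eps'>0$,
\begin{equation}\label{cavity}
\EE(R)\le CN^{\eps'}\Big(\frac1N+\int_0^U\E\big[\Theta(R_u)\1_{|Y(R_u)|\le K}\big]\,du\Big).
\end{equation}
\end{Thm}

\subsection{Preliminary study of the damped resolvent}

We denote by $R^{(j)}$ the inverse of the matrix obtained from $R^{-1}$ by deleting its $j$-th row and column. For $s\ge0$, we set
\[
R^{j,s}:=(R^{-1}+\omega s\,e_je_j^T)^{-1},\qquad \beta_{j,s}:=\min(1,s|R_{jj}|).
\]

\begin{Lem}\label{lemupdate}
Every $R\in\RR$ is symmetric with positive definite real part, and satisfies the following estimates.
\begin{enumerate}
\item We have $\sum_kw_{jk}\le N\nu$ and $\theta_j\le h\sum_kw_{jk}^a\le2\nu^a$. Moreover $|Y|\le\overline Y\le C|Y|$ and $\Theta\le C\nu^a(1+|Y|)$.
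\item We have $|Y(R^{(j)})-Y(R)|\le C\theta_j$ and $|\tr R^{(j)}-\tr R|\le N\nu$.
\item We have $|Y(R^{j,s})-Y(R)|\le C\theta_j$ and
\begin{equation}\label{varrate}
h\sum_j\int_0^\infty|Y(R^{j,s})-Y(R)|\,\frac{ds}{s^{1+a}}\le C(\log N)\,\Theta(R).
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
The identity $\Re R=R^*(\Re P)R$ gives the positivity and the Ward inequality $\sum_kw_{jk}\le N\nu$. The rest of (1) follows from Hölder's inequality and from $R_{jj}^a\in\KK$.

If $v,v'$ have nonnegative real parts and $|v-v'|\le d$, then
\begin{equation}\label{power}
|v^a-v'^a|\le Cd\,(|v|+d)^{a-1}.
\end{equation}
This is the mean value inequality when $d\le|v|/2$, and otherwise both powers are $O(d^a)$. Now $R^{(j)}_{kk}=R_{kk}-R_{jk}^2/R_{jj}$ for $k\neq j$, and the right-hand side vanishes for $k=j$. This proves (2).

Since $|\arg(\omega R_{jj})|\le3\pi/4$, we have $|1+\omega sR_{jj}|\ge c(1+s|R_{jj}|)$. Hence
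\[
|R^{j,s}_{kk}-R_{kk}|=\frac{s|R_{jk}|^2}{|1+\omega sR_{jj}|}\le C\beta_{j,s}w_{jk}.
\]
The first claim of (3) follows from \eqref{power}. For the second one, write $w=w_{jk}$ and $q=|R_{kk}|$. We change variables to $s|R_{jj}|$ and split the integral at $\min(1,q/w)$ and at $1$. This gives
\[
\int_0^\infty\beta_{j,s}w\,(q+\beta_{j,s}w)^{a-1}\frac{ds}{s^{1+a}}\le C|R_{jj}|^a\,w(q+w)^{a-1}\Big(1+\log_+\frac wq\Big).
\]
Finally $w/q=w_{kj}/|R_{jj}|\le N/|R_{jj}|$, and $x^a(1+\log_+(N/x))\le C(\log N)(1+x^a)$ for all $x>0$. Summing over $j$ and $k$ yields \eqref{varrate}.
\end{proof}

If $S$ is a nonnegative diagonal matrix, the eigenvalues $\varsigma_k$ of $SR$ are those of $S^{1/2}RS^{1/2}$, so they have nonnegative real parts. For $\Re t>0$ we may thus define
\[
D(t,S):=\prod_k(1+t\varsigma_k)^{-1/2}.
\]
This is a continuous determination of $\det(1+tSR)^{-1/2}$. It is holomorphic in $t$, and bounded by $2^{n/4}$ for $|\arg t|\le\pi/4$. We introduce the processes
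\[
D_u:=D(\omega,S_u),\qquad Y_u:=Y(R_u),\qquad V_u:=\sum_{v\le u}|Y_v-Y_{v^-}|.
\]
The first two are smooth functions of a pure jump process of finite variation, so their increments are the sums of their jumps. In particular $|Y_u-Y_0|\le V_u$.

\begin{Prop}[Itô's formula]\label{propIto}
Assume that $|Y(R)-y|\le3\delta$, and let $u\le U$.
\begin{enumerate}
\item We have $\E D_u=1-\kappa\omega^a\int_0^u\E[D_vY_v]\,dv$.
\item With $\Lambda:=\nu^{-a/2}$, we have $\E[|D_u|^pe^{\Lambda V_u}]\le e^{C_pu}$ for every $p\ge0$. In particular $\E V_U\le CU/\Lambda$, and $\P(V_U>\delta)$ is negligible.
\item In case \textbf{(C1)}, we have $|D_u|\le1$, and $\E|D_U|$ is negligible.
\end{enumerate}
\end{Prop}

\begin{proof}
A jump of size $s$ of $S^j$ at time $u$ replaces $R_{u^-}$ by $R_{u^-}^{j,s}$. It multiplies $D$ by $(1+\omega s(R_{u^-})_{jj})^{-1/2}$, where the root is the principal one by continuity in $s$. For fixed $N$, the process $D$ and the entries of $R_u$ are bounded. We may therefore compensate the jumps, and \eqref{LK} gives (1).

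For (2), consider $Q_u:=|D_u|^pe^{\Lambda_uV_u}$, where $\Lambda_u\in[\Lambda,2\Lambda]$ is deterministic. A jump $\Delta Y$ of $Y$ satisfies $\Lambda|\Delta Y|\le C\nu^{a/2}$. Hence the jump $(j,s)$ multiplies $Q$ by at most $1+C\beta_{j,s}+C\Lambda|\Delta Y|$. By Lemma \ref{lemupdate}, the last two terms, summed over $j$ and integrated against the Lévy measure, are bounded by
\[
C\overline Y(R_u)+C\Lambda(\log N)\,\Theta(R_u)\le C(1+|Y_u|)\le C_p(1+V_u).
\]
We choose $\Lambda_u:=2\Lambda-C_pu$, which is allowed since $\Lambda\ge N^{a\eps/2}\ge C_pU$. The drift of $Q$ is then at most $C_pQ$. Thus $e^{-C_pu}Q_u$ is a nonnegative local supermartingale, which proves the bound. The two consequences follow from the inequalities of Jensen and Markov, with $p=0$.

In case \textbf{(C1)}, a jump multiplies $|D|$ by at most $(1+s^2|(R_{u^-})_{jj}|^2)^{-1/4}$. Therefore $|D_u|\le1$, and $|D_u|\exp(c\int_0^u\overline Y(R_v)\,dv)$ is a supermartingale. On $\{V_U\le\delta\}$, Proposition \ref{proplimit} gives $\overline Y(R_v)\ge\Re Y_v\ge\delta$. We conclude that $\E|D_U|\le e^{-c\delta U}+\P(V_U>\delta)$.
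\end{proof}

\subsection{Proof of Theorem \ref{thmcavity}}

\begin{proof}
\textbf{Step 1: Choice of a contour.} Write $X_j=(S_1^j/2)^{1/2}\xi_j$ with independent standard Gaussian variables $\xi_j$. Integrating them out gives $\E e^{-tX^TRX}=L(t):=\E D(t,S_1)$ for $t>0$. Hence
\[
\E\big(\zeta+iX_0+X^TRX\big)^{-r}=\frac1{\Gamma(r)}\int_0^\infty t^{r-1}e^{-t\zeta}e^{-h\sigma t^\alpha}L(t)\,dt.
\]
On the sector $|\arg t|\le\pi/4$, the function $L$ is holomorphic and bounded, and $|e^{-h\sigma t^\alpha}|\le1$. We can thus move the contour to $[0,\omega T]\cup(\omega T+\R_+)$, where $T:=U^{1/a}$. By self-similarity,
\begin{equation}\label{selfsim}
L(\omega t)=\E D_{t^a},\qquad 0<t\le T.
\end{equation}

\textbf{Step 2: The horizontal half-line.} Let $\check R:=(R^{-1}+\omega TS_1)^{-1}\in\RR$. For $s\ge0$,
\[
\det\big(1+(\omega T+s)S_1R\big)=\det(1+\omega TS_1R)\,\det(1+sS_1\check R),
\]
and the last determinant has modulus at least $1$. So $|L(\omega T+s)|\le\E|D_U|$. Since $\Re\zeta\ge1/N$, the half-line contributes at most $CNe^{-T\Re(\omega\zeta)}\E|D_U|$.

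In case \textbf{(C1)}, this is negligible by Proposition \ref{propIto} (3). In case \textbf{(C2)}, it is at most $CNe^{-T/\sqrt2+CU}$, which is negligible because $a<1$. The part $|t|\ge T$ of the integral \eqref{defphi} defining $\varphi_r(Y_0)$ is negligible too. Here we use $\Re Y_0\ge\delta$ in case \textbf{(C1)}, and $\Re(\omega\zeta)\ge1/\sqrt2$ in case \textbf{(C2)}.

\textbf{Step 3: The segment.} On $[0,\omega T]$ we have $|e^{-t\zeta}L(t)|\le C$, by \eqref{selfsim} and Proposition \ref{propIto}. Replacing $e^{-h\sigma t^\alpha}$ by $1$ therefore costs at most $C(\log N)^C/N$. Next, Proposition \ref{propIto} (1) and Duhamel's formula give
\[
\E D_u-e^{-\kappa\omega^auY_0}=-\kappa\omega^a\int_0^ue^{-\kappa\omega^a(u-v)Y_0}\,\E\big[D_v(Y_v-Y_0)\big]\,dv.
\]
In case \textbf{(C1)}, this is bounded by $\kappa U\,\E V_U$. In case \textbf{(C2)}, we split according to whether $|D_v|\le N^{\eps'}$ and apply Proposition \ref{propIto} (2) with $p=1+1/\eps'$. We obtain
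\[
\E[|D_v|V_v]\le N^{\eps'}\E V_U+N^{-1}e^{Cv}.
\]
The difference is then at most $Ce^{Cu}N^{\eps'}(N^{-1}+\E V_U)$. With $u=|t|^a$, the factor $e^{Cu}$ is absorbed by $|e^{-t\zeta}|\le e^{-|t|/\sqrt2}$. In both cases, integration over the segment yields
\[
\EE(R)\le CN^{2\eps'}\big(N^{-1}+\E V_U\big).
\]

Since $\eps'$ is arbitrary, the first claim follows from $\E V_U\le CU\nu^{a/2}$. For the second one, \eqref{varrate} gives
\[
\E V_U\le C(\log N)\int_0^U\E\,\Theta(R_u)\,du.
\]
The indicator in \eqref{cavity} can be inserted at a negligible cost, because $\Theta\le CN$ and $\{|Y_u|>K\}\subset\{V_U>\delta\}$.
\end{proof}

\section{Weak and strong error estimates for the Stieltjes transform}\label{secStieltjes}

\begin{Thm}\label{thmstieltjes}
Let $\eps\in(0,1)$, $\eps'>0$ and $p\ge1$. For all $z\in\DD_\eps$, we have
\begin{equation}\label{weak}
|\E m_N(z)-m_\alpha(z)|\le\frac{CN^{\eps'}}{N\eta}
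\end{equation}
and
\begin{equation}\label{strong}
\|m_N(z)-m_\alpha(z)\|_p\le\frac{C}{\sqrt{N\eta\,\ell}}.
\end{equation}
\end{Thm}

\begin{Rq}
For \eqref{intro1}, it is essential that \eqref{strong} loses no factor depending on $N$, and that its singularity at $\eta=0$ is integrable. Concentration inequalities based on interlacing only give $N^{-1/2}\eta^{-1}$.
\end{Rq}

To reach moments of all orders, we work with weights that hardly depend on a single row. For a real symmetric matrix $B$ of size $N-1$, $N$ or $N+1$, and for a fixed $p\ge0$, we set
\[
\Delta(B):=\Re\Big(\frac1N\tr(\zeta+iB)^{-1}-\varphi_1(y)\Big),\qquad M(B):=\big(\Delta(B)^2+\nu\big)^{1/2},\qquad W(B):=M(B)^p.
\]
These functions are invariant under permutations of the indices. By Lemma \ref{lemupdate} (2), deleting an index changes $\Delta$ by at most $\nu$, and hence multiplies $W$ by $1+O(\sqrt\nu)$. When no argument is written, it is $\tilde H$.

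The next proposition improves the deterministic bound $\Theta=O(\nu^a)$ to $O(\nu)$ in expectation. It is proved in Appendix \ref{appB}.

\begin{Prop}[Weighted Ward inequality]\label{propWard}
Let $n\in\{N-1,N\}$ and $u\in[0,U]$. Let $B$ be an $n\times n$ principal submatrix of $\tilde H$, and $R:=(\zeta+\omega S_u+iB)^{-1}$, with $S$ independent of $B$. Then
\[
\E\big[W(B)\,\Theta(R)\,\1_{|Y(R)|\le K}\big]\le C\nu\,\E W.
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thmstieltjes}]
Let $R:=(\zeta+i\tilde H)^{-1}$, $Y:=Y(R)$ and $\Theta:=\Theta(R)$. The quantities $R',Y',\Delta',M',W'$ are those of the minor obtained by deleting the index $1$, and $\E_1$ is the conditional expectation given this minor. Set $\EE':=\EE(R')\1_{|Y'-y|\le3\delta}$. By the Schur complement formula,
\begin{equation}\label{schur}
|\E_1R_{11}^r-\varphi_r(Y')|\le\EE'\quad\text{on }\{|Y'-y|\le3\delta\},\qquad r\in\{a,1\}.
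\end{equation}
Theorem \ref{thmcavity}, Proposition \ref{propWard} and exchangeability give, for every $\eps'>0$,
\begin{equation}\label{inputs}
\EE'\le CN^{-c_0},\qquad \E[W'\EE']\le CN^{\eps'}\nu\,\E W,\qquad \E\big[W(\theta_1+\Theta)\1_{|Y|\le K}\big]\le C\nu\,\E W.
\end{equation}
The variables $|R_{11}|$, $|Y|$, $\Theta$ and $M$ are at most $CN$, while $M\ge N^{-1/2}$. Events of negligible probability can therefore be discarded in all the estimates below.

\textbf{Step 1: A decomposition.} Let $\chi:\CC\to[0,1]$ be a $C$-Lipschitz function, equal to $1$ for $|x-y|\le\delta$ and to $0$ for $|x-y|\ge2\delta$. The function $g(x):=\chi(x)(x-\Phi(x))$ is bounded and Lipschitz. Let $f$ be a Lipschitz function vanishing for $|x-y|\ge2\delta$. By exchangeability,
\begin{equation}\label{decomp}
\E\big[Wf(Y)(Y-\Phi(Y))\big]=\gamma\,\E\big[Wf(Y)(R_{11}^a-\varphi_a(Y))\big]=I_1+I_2+I_3.
\end{equation}
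Here $I_1$ is the error made by replacing $W$ with $W'$, $I_2$ is the error made by then replacing $Y$ with $Y'$, and $I_3:=\gamma\,\E[W'f(Y')(R_{11}^a-\varphi_a(Y'))]$.

Recall that $|Y-Y'|\le C\theta_1\le C\nu^a$. Let $f^*$ be the essential supremum of $|f|+|\nabla f|$ on the disc of center $Y$ and radius $C\nu^a$. It vanishes if $|Y|>K$. Exchangeability allows us to replace $\gamma|R_{11}|^a$ by $\overline Y(R)$ in the bound for $I_1$, and $(1+\gamma|R_{11}|^a)\theta_1$ by $\Theta$ in the bound for $I_2$. Together with \eqref{schur}, this gives
\[
|I_1|\le C\sqrt\nu\,\E[W|f(Y)|],\qquad |I_2|\le C\,\E\big[Wf^*\Theta\1_{|Y|\le K}\big],\qquad |I_3|\le\E\big[W'|f(Y')|\EE'\big].
\]
Note that $I_1=0$ when $W=1$.

\textbf{Step 2: A priori estimate on $Y$.} Take $W=1$ and $f=\chi\bar g|g|^{2k-2}$ for an integer $k\ge1$. Both $f^*$ and $|f(Y')|$ are at most $C(|g(Y)|+\nu^a)^{2k-2}$. The deterministic bounds on $\Theta$ and $\EE'$ give
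\[
\E|g(Y)|^{2k}\le CN^{-c_0}\,\E\big(|g(Y)|+\nu^a\big)^{2k-2},
\]
and hence $\|g(Y)\|_{2k}\le C_kN^{-c_0/2}$. By Proposition \ref{proplimit} (1), the event
\begin{equation}\label{gap}
N^{-c_0/4}<|Y-y|\le\delta
\end{equation}
has negligible probability.

We now let $\eta$ vary with $E$ and $H$ fixed. Increasing $\eta$ keeps $z$ in $\DD_\eps$. With $G=(H-z)^{-1}$, we have $Y=\ell^{-a}N^{-1}\sum_j(-iG_{jj})^a$. Thus $|Y|\le\eta^{-2a}$ and $|y|\le C\eta^{-a}$, so $|Y-y|\le\delta$ holds surely when $\eta$ exceeds a constant $\eta_*$. Moreover $|\eta\partial_\eta G_{jj}|\le|G_{jj}|$, whence $|\eta\partial_\eta Y|\le C|Y|$.

Using also the uniform continuity of $y$, we find a constant $c>0$ with the following property: if $|Y-y|\le N^{-c_0/4}$ at height $\eta$, then $|Y-y|\le\delta$ at all heights in $[(1-c)\eta,\eta]$. Any point of $\DD_\eps$ below height $\eta_*$ is reached from that height in $O(\log N)$ such steps. Excluding \eqref{gap} at each step shows that
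\begin{equation}\label{apriori}
\P\big(|Y-y|>N^{-c_0/4}\big)\ \text{ is negligible.}
\end{equation}

\textbf{Step 3: Second moment of $Y$.} Take any $p\ge0$ and $f=\chi\bar g$, so that $f^*\le C$. By \eqref{apriori}, we may assume that $|f(Y')|\le CN^{-c_0/4}$. Using \eqref{inputs} with $\eps'=c_0/4$, we get
\[
\E[W|g(Y)|^2]\le C\sqrt\nu\,\E[W|g(Y)|]+C\nu\,\E W.
\]
The Cauchy--Schwarz inequality, Proposition \ref{proplimit} (1) and \eqref{apriori} then yield
\begin{equation}\label{second}
\E[W|Y-y|^2]\le C\nu\,\E W.
\end{equation}

\textbf{Step 4: The weak error.} Take $W=1$ and $f=\chi$ in \eqref{decomp}. This gives $|\E g(Y)|\le CN^{\eps'}\nu$. Near $y$, we have
\[
g(x)=(1-\Phi'(y))(x-y)+O(|x-y|^2).
\]
By \eqref{apriori} and \eqref{second}, it follows that $|\E Y-y|\le CN^{\eps'}\nu$. We now use \eqref{schur} with $r=1$ and expand $\varphi_1$ at $y$:
\[
|\E R_{11}-\varphi_1(y)|\le C\big(\E\EE'+\E\theta_1+|\E Y-y|+\E|Y-y|^2+N^{-1}\big)\le CN^{\eps'}\nu.
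\]
By \eqref{rescale} and Proposition \ref{proplimit} (2), the left-hand side is $\ell\,|\E m_N(z)-m_\alpha(z)|$. This proves \eqref{weak}.

\textbf{Step 5: The strong error.} By exchangeability,
\[
\E[M^p\Delta^2]=\E\big[M^p\Delta\,\Re(R_{11}-\varphi_1(y))\big].
\]
We have $|M^p\Delta-M'^p\Delta'|\le C\nu M'^p$. Moreover $\Re R_{11}\ge0$, and $\E_1\Re R_{11}\le C$ on $\{|Y'-y|\le3\delta\}$. Replacing $M^p\Delta$ by $M'^p\Delta'$ thus costs at most $C\nu\,\E M^p$.

By \eqref{schur}, the remaining term is bounded, up to a negligible error, by
\[
C\,\E\big[M'^{\,p+1}\big(\EE'+\theta_1+|Y-y|\big)\big]\le C\sqrt\nu\,\E M^{p+1}.
\]
Here we applied \eqref{inputs}, with $\eps'=\eps/2$, and \eqref{second} to the weight $M^{p+1}$. Therefore
\[
\E M^{p+2}\le C\nu\,\E M^p+C\sqrt\nu\,\E M^{p+1},
\]
and Hölder's inequality gives $\|M\|_{p+2}\le C\sqrt\nu$. Since $\Delta=\ell\Im(m_N-m_\alpha)(z)$, this is \eqref{strong} for the imaginary part.

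To conclude, we apply this bound on $\DD_{\eps/2}$. The derivative of a holomorphic function at $z$ is at most $C/\eta$ times the mean of the modulus of its imaginary part on the circle of center $z$ and radius $\eta/2$. Hence $\|\partial_z(m_N-m_\alpha)(z)\|_p\le C\eta^{-1}(N\eta\ell)^{-1/2}$ on $\DD_\eps$. Integrating along the vertical half-line above $z$ proves \eqref{strong}.
\end{proof}

\section{Rate of convergence and Donsker's theorem}\label{secmain}

We use the following result of Benaych-Georges, Guionnet and Male \cite{BGM}: for Lévy matrices, the finite-dimensional marginals of the process $(Z_N(z))_{z\in\CC\setminus\R}$ defined by \eqref{defZ} converge to those of a centered Gaussian process $Z$. It only serves to identify the limit law. The upper and lower bounds on the rate do not depend on it. We denote by $C_0(\R)$ the Banach space of continuous functions vanishing at infinity.

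\begin{Thm}\label{thmmain}
Let $\alpha\in(0,2)$.
\begin{enumerate}
\item For every $\eps>0$, we have $\|\E F_N-F_\alpha\|_\infty\le C_\eps N^{-1+\eps}$.
\item The process $Z$ has a holomorphic version, and
\[
\GG(E):=-\frac1\pi\int_0^\infty\Re Z(E+is)\,ds
\]
defines a centered Gaussian element of $C_0(\R)$. There are random elements $\GG_N$ of $C_0(\R)$, converging in law to $\GG$, such that
\[
\E\big\|\sqrt N(F_N-F_\alpha)-\GG_N\big\|_\infty\longrightarrow0.
\]
\item We have $\sqrt N\,\E\|F_N-F_\alpha\|_\infty\to\E\|\GG\|_\infty$, and this limit belongs to $(0,\infty)$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor}
The following convergences hold in law.
\begin{enumerate}
\item If $f$ is left-continuous and of bounded variation on $\R$, then
\[
\sqrt N\int f\,d(\mu_N-\mu_\alpha)\longrightarrow-\int\GG\,df.
\]
\item If $k/N\to q\in(0,1)$ and $E_q:=F_\alpha^{-1}(q)$, then
\[
\sqrt N\big(\lambda_k-F_\alpha^{-1}(k/N)\big)\longrightarrow-\frac{\GG(E_q)}{f_\alpha(E_q)}.
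\]
\end{enumerate}
\end{Cor}

\begin{Rq}
As in \cite{BG13}, the entries are exactly stable, and our proof uses this. We do not determine whether the factor $N^\eps$ in Theorem \ref{thmmain} (1) can be removed. The process $\GG$ is not identically zero, but we do not claim that its variance is positive at every energy.
\end{Rq}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Fix $\eps\in(0,1/8)$ and set $\eta_0=\eta_0(E):=N^{-1+2\eps}\max(1,|E|)$. If $\eta\ge\eta_0$, the disc of center $z$ and radius $\eta/2$ is contained in $\DD_\eps$.

For a probability measure $\mu$ with distribution function $F$ and Stieltjes transform $m$, let
\[
F^\eta(E):=\int\Big(\frac12+\frac1\pi\arctan\frac{E-\lambda}{\eta}\Big)\,d\mu(\lambda).
\]
Then $\partial_EF^\eta=\pi^{-1}\Im m$, $\partial_\eta F^\eta=\pi^{-1}\Re m$, and $F^\eta(E)\to1/2$ as $\eta\to\infty$. By Fubini's theorem,
\begin{equation}\label{unsmooth}
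|F(E)-F^\eta(E)|\le\int\min\Big(1,\frac{\eta}{|\lambda-E|}\Big)\,d\mu(\lambda)\le C\eta\int_\eta^\infty\Im m(E+is)\,\frac{ds}s.
\end{equation}

\textbf{Step 1: The expected distribution function.} On $\DD_\eps$, both $|m_\alpha|$ and $|\E m_N|$ are at most $C/\ell$, by Proposition \ref{proplimit} and \eqref{strong}. For $\mu=\mu_\alpha$ or $\mu=\E\mu_N$, and $\eta=\eta_0$, the right-hand side of \eqref{unsmooth} is therefore at most $CN^{-1+3\eps}$.

These two measures are symmetric, so $\E F_N^\eta-F_\alpha^\eta$ vanishes on the imaginary axis. We join $z_0=E+i\eta_0$ to $i|z_0|$ by the circular arc centered at $0$. This arc lies in $\DD_\eps$, and $\int|dz|/\eta\le C\log N$ along it. By \eqref{weak},
\[
|\E F_N^{\eta_0}(E)-F_\alpha^{\eta_0}(E)|\le CN^{-1+3\eps}.
\]
These bounds are uniform in $E$ and $\eps$ is arbitrarily small, so (1) follows.

\textbf{Step 2: A uniform bound on $Z_N$.} We first record two facts. The Euclidean norm $\varrho$ of a row of $H$ satisfies $\E\varrho^a\le C$. Indeed, by the Gaussian representation and Jensen's inequality, $\E\varrho^a$ is bounded by the moment of order $a/2$ of a fixed positive $a$-stable law. Next, if $B_1,B_2$ are real symmetric and $B_1-B_2$ has rank at most $4$, the resolvent identity gives
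\begin{equation}\label{finiterank}
|\tr(B_1-z)^{-1}-\tr(B_2-z)^{-1}|\le\frac8\eta\min\Big(1,\frac{\|B_1-B_2\|}\eta\Big).
\end{equation}

We apply the Efron--Stein inequality to the independent vectors $(H_{kj})_{j\ge k}$, and use $\min(1,x)^2\le x^a$. This gives $\|\eta Z_N(z)\|_2\le C\eta^{-a/2}$. On $\DD_\eps$, \eqref{strong} gives $\|\eta Z_N(z)\|_{10}\le C(\eta/\ell)^{1/2}$. Since $\eta\le\ell$, we obtain
\[
\E|\eta Z_N(z)|^6\le\|\eta Z_N(z)\|_2\,\|\eta Z_N(z)\|_{10}^5\le C\ell^{-a/2}(\eta/\ell)^2.
\]
Let $\tau:=a/20$, and let $\Xi_N$ be the smallest number such that
\begin{equation}\label{envelope}
|Z_N(z)|\le\Xi_N\,\eta^{\tau-1}\ell^{-2\tau}\qquad\text{whenever }\eta\ge\eta_0(E).
\end{equation}
The sub-mean value inequality for $|Z_N|^6$ on discs of radius $\eta/2$ yields
\[
\E\,\Xi_N^6\le C\int_{\DD_\eps}\E|\eta Z_N(z)|^6\Big(\frac{\ell^2}{\eta}\Big)^{6\tau}\frac{dE\,d\eta}{\eta^2}\le C\int_{\CC_+}\ell^{12\tau-2-a/2}\,\eta^{-6\tau}\,dE\,d\eta.
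\]
The last integral is finite because $6\tau<a/2$.

\textbf{Step 3: Convergence in law.} We define
\[
\GG_N(E):=\sqrt N\big(F_N^{\eta_0}-\E F_N^{\eta_0}\big)(E)=-\frac1\pi\int_{\eta_0(E)}^\infty\Re Z_N(E+is)\,ds.
\]
By \eqref{envelope}, $\GG_N$ is continuous and $|\GG_N(E)|\le C\,\Xi_N\max(1,|E|)^{-\tau}$. We apply \eqref{unsmooth} to $\mu_N$, writing $m_N=\E m_N+N^{-1/2}Z_N$. Together with Step 1 and \eqref{envelope}, this gives
\begin{equation}\label{remainder}
\big\|\sqrt N(F_N-F_\alpha)-\GG_N\big\|_\infty\le CN^{-1/2+3\eps}+C\,\Xi_NN^{-\tau(1-2\eps)}.
\end{equation}
The right-hand side tends to $0$ in $L^1$.

By Montel's theorem, the pairs $(Z_N,\Xi_N)$ are tight, for the topology of locally uniform convergence on $\CC_+$. (In particular, it is immaterial in \cite{BGM} whether the entries are divided by $N^{1/\alpha}$ or by an equivalent sequence.) Every limit point $(Z,\Xi)$ satisfies \eqref{envelope} on the whole of $\CC_+$, and its first component is a holomorphic version of the Gaussian process of \cite{BGM}. Hence $\GG$ is a well-defined centered Gaussian element of $C_0(\R)$.

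Along a convergent subsequence, we may assume by Skorokhod's representation that the convergence is almost sure. For $t\in(0,1)$, the regions $s\le t$, $s\ge1/t$ and $|E|\ge1/t$ contribute at most $C\,\Xi_Nt^\tau$ to $\GG_N$, and similarly for $\GG$. On the remaining compact region, $Z_N$ converges uniformly. Thus $\|\GG_N-\GG\|_\infty\to0$, which proves (2). Since $\|\GG_N\|_\infty$ is bounded in $L^6$, we also obtain the convergence in (3), with a finite limit.

\textbf{Step 4: The limit is positive.} Let $\eta_1\ge1$ and $f(x):=\eta_1^2/(\eta_1^2+x^2)$, so that $\tr f(H)=N\eta_1\Im m_N(i\eta_1)$. Let $H^\circ$ be obtained from $H$ by setting to zero all the entries of the first two rows and columns, except $H_{12}=H_{21}$. Then $\tr f(H^\circ)$ is the sum of $2f(H_{12})$ and of a variable independent of $H_{12}$.

The matrix $H-H^\circ$ is independent of $H_{12}$, has rank at most $4$, and satisfies $\E\|H-H^\circ\|^a\le C$. By \eqref{finiterank}, there is a deterministic number $b_N$ such that
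\[
\big|\E[\tr f(H)\mid H_{12}]-b_N-2f(H_{12})\big|\le C\eta_1^{-a}.
\]
We fix $\eta_1$ so that the right-hand side is at most $1/10$. The values of the conditional expectation on $\{|H_{12}|\le\eta_1/3\}$ and on $\{|H_{12}|\ge3\eta_1\}$ then differ by at least $1$. These events have probabilities at least $c$ and $c/N$, so the conditional expectation has variance at least $c/N$. As the entries are independent, Bessel's inequality gives
\[
\Var\tr f(H)\ge\sum_{j<k}\Var\E[\tr f(H)\mid H_{jk}]\ge cN.
\]
Therefore $\|Z_N(i\eta_1)\|_2\ge c$. Since $Z_N(i\eta_1)$ is bounded in $L^6$, we get $\E|Z_N(i\eta_1)|\ge c$. Finally, integration by parts gives $|Z_N(i\eta_1)|\le\pi\eta_1^{-1}\sqrt N\,\|F_N-\E F_N\|_\infty$. With (1), this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim follows from $\int f\,d(\mu_N-\mu_\alpha)=-\int(F_N-F_\alpha)\,df$.

For the second one, fix $x\in\R$ and let $x_N:=F_\alpha^{-1}(k/N)+x/\sqrt N$. The event $\{\lambda_k\le x_N\}$ is
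\[
\Big\{\sqrt N(F_N-F_\alpha)(x_N)+\sqrt N\big(F_\alpha(x_N)-k/N\big)\ge0\Big\}.
\]
Since $f_\alpha$ is continuous and positive, the variable in this event converges in law to $\GG(E_q)+xf_\alpha(E_q)$. The distribution functions thus converge at every continuity point of the claimed limit.
\end{proof}

\appendix

\section{Estimates on the limit equation}\label{appA}

\begin{proof}[Proof of Proposition \ref{proplimit}]
We let $(\gamma,\zeta)$ range over the closures of the parameter sets in \textbf{(C1)} and \textbf{(C2)}. These are compact, and they allow $\Re\zeta=0$ and, in the second case, $\gamma=0$. The integral \eqref{defphi} is jointly continuous in $(\zeta,x)$ and holomorphic in $x$, for $\Re x>0$ in the first case and for $x\in\CC$ in the second. If $\gamma=0$, then $\Phi=0$ and $y=0$. Assume now that $\gamma>0$.

Let $S_*$ be a positive random variable with $\E e^{-tS_*}=e^{-\kappa t^a}$. It is unbounded, has a bounded density, and satisfies $\E S_*^{-1}<\infty$. For $w\neq0$ with $\Re w\ge0$, we have
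\begin{equation}\label{repr}
\varphi_a(w^a)=\E(\zeta+wS_*)^{-a}.
\end{equation}
This follows from Fubini's theorem if $\Re\zeta>0$, and then by dominated convergence if $\Re\zeta=0$. Likewise $\varphi_1(w^a)=\E(\zeta+wS_*)^{-1}$ when $\Re w>0$.

By \eqref{repr}, $\Phi$ maps $\KK\setminus\{0\}$ into itself, and the interior of $\KK$ into itself. On $\KK\setminus\{0\}$ we also have
\[
\frac{c\gamma}{1+|x|}\le|\Phi(x)|\le\frac{C\gamma}{|x|}.
\]
The lower bound comes from the real part of \eqref{repr}. The upper bound comes from \eqref{defphi} on the ray $\R_+$, and extends to $\Re\zeta=0$ by continuity. Every fixed point in $\KK\setminus\{0\}$ thus satisfies $c\gamma\le|x|\le C\sqrt\gamma$.

If $\Re\zeta>0$, then $\Phi$ is continuous and bounded on $\KK$, and $\Phi(0)\ne0$. Brouwer's theorem provides a nonzero fixed point. Passing to the limit provides one for $\Re\zeta=0$.

No nonzero fixed point lies on the boundary of $\KK$. Indeed, let $w=ib$ with $b>0$. With positive probability, $\zeta+wS_*$ has a positive imaginary part. Then $(\zeta+wS_*)^{-a}$ is not on the extreme ray $\{\arg x=\pi a/2\}$ of $\KK$. The expectation \eqref{repr} is therefore not on this ray, whereas $w^a$ is. The case $b<0$ is symmetric.

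The interior of $\KK$ is conformally equivalent to a disc, and $\Phi$ is not the identity. By the Schwarz lemma, the fixed point $y$ is unique and $\Phi'(y)\neq1$. Uniqueness and the bounds on $|y|$ imply that $y$ is continuous on the compact parameter sets. Hence $|1-\Phi'(y)|\ge c$, and $\Re y\ge c$ in case \textbf{(C1)}. Point (1) follows by compactness and Taylor's formula.

The formula $m_\alpha(z)=i\ell^{-1}\varphi_1(y)$ is the description of $\mu_\alpha$ from \cite{BAG,BDG}, in the form recalled in \cite[Section 2]{ALY}, after the change of variables $t\mapsto t/\ell$. It shows that $m_\alpha$ extends continuously to the real axis. There, with $w=y^{1/a}$, we have $\Im m_\alpha=\ell^{-1}\Re\E(\zeta+wS_*)^{-1}>0$, because $\Re w>0$. This proves (2).
\end{proof}

\section{Proof of Proposition \ref{propWard}}\label{appB}

\begin{proof}
\textbf{Step 1: Adding an index.} We enlarge $B$ to a matrix $\hat B$ by adding an index $0$, with an independent row $(X_0,X)$ whose entries have the law of those of $\tilde H$. We enlarge $S_u$ by adding $S_u^0$, and denote by $\hat R\in\RR$ the corresponding resolvent. The law of the enlarged pair is invariant under permutations of the $n+1$ indices.

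In Steps 1 and 2, we condition on $(B,S_u)$, assume that $|Y(R)|\le K$, and fix $j\in\{1,\dots,n\}$. Set
\[
A:=\zeta+\omega S^0_u+iX_0+X^TRX,\qquad b:=R_{jj}^{-1/2}(RX)_j,\qquad J:=|A|+|b|^2.
\]
Block inversion gives $\hat R_{j0}=-i(RX)_j/A$ and $\hat R_{jj}=R_{jj}(A-b^2)/A$. For $r\in\{0,a\}$, we deduce that
\begin{equation}\label{enlarge}
|\hat R_{jj}|^r\,\hat w_{j0}=\frac{|R_{jj}|^r\,|b|^2}{|A|^{1+r}|A-b^2|^{1-r}}\ge|R_{jj}|^r\,\frac{|b|^2}{J^2}.
\end{equation}

\textbf{Step 2: A lower bound.} We claim that
\begin{equation}\label{lower}
\E\big[|b|^2J^{-2}\big]\ge c\,\theta_j.
\end{equation}
Write $X_k=(\Sigma_k/2)^{1/2}\xi_k$, where the $\Sigma_k$ are copies of $S_1^1$, the $\xi_k$ are standard Gaussian, and all these variables are independent. For nonnegative coefficients $x_k$, stability gives
\begin{equation}\label{stable}
\sum_kx_k\Sigma_k\overset{\text{law}}{=}C\Big(h\sum_kx_k^a\Big)^{1/a}S_*,
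\end{equation}
with $S_*$ as in Appendix \ref{appA} and $C$ depending only on $\alpha$.

We first show that $Q:=\sum_{k\ne l}\Sigma_k\Sigma_l|R_{kl}|^2$ satisfies $\E Q^{a/2}\le C$, using the classical decoupling by a random partition (see \cite{dlPG}). For a uniformly chosen subset $I$ of the indices, let $Q_I$ be the same sum restricted to $k\in I$ and $l\notin I$. We have $Q_I\le Q$, and the mean of $Q_I$ over $I$ is $Q/4$. The mean of $Q_I^{a/2}$ is therefore at least $Q^{a/2}/4$, so it suffices to bound $\E Q_I^{a/2}$ for fixed $I$.

We integrate out $(\Sigma_k)_{k\in I}$ with \eqref{stable}, and then use the concavity of $x\mapsto x^a$:
\[
\E Q_I^{a/2}=C\,\E\Big(h\sum_{k\in I}|R_{kk}|^a\Big(\sum_{l\notin I}w_{kl}\Sigma_l\Big)^a\Big)^{1/2}\le C\,\overline Y(R)^{1/2}\,\E\Big(\sum_{l\notin I}\overline w_l\Sigma_l\Big)^{a/2}.
\]
Here $(\overline w_l)_l$ is a convex combination of the rows $(w_{kl})_l$, so $\sum_l\overline w_l\le N\nu$ and $h\sum_l\overline w_l^{\,a}\le2\nu^a$. A second use of \eqref{stable} bounds the right-hand side by $C$.

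Now let $d_k:=|R_{kk}|+w_{jk}$, so that $h\sum_kd_k^a\le C$. For a constant $K'$, consider the event
\[
\Omega:=\Big\{S_u^0+|X_0|\le1,\quad \sum_kd_k\Sigma_k\le K',\quad Q\le K'\Big\}.
\]
If $K'$ is large enough, then $\P(\Omega\mid\Sigma_k)\ge1/2$ on $\{\Sigma_k\le1/d_k\}$, for every $k$. Indeed, the first condition holds with probability tending to $1$, since $hU\to0$. The sum $\sum_{l\ne k}d_l\Sigma_l$ is tight by \eqref{stable}. The terms of $Q$ that do not involve $k$ are controlled by the moment bound above. Those that involve $k$ add up to at most $2\sum_{l\ne k}w_{kl}\Sigma_l$, which is tight by \eqref{stable} and Lemma \ref{lemupdate}.

Let $\E_\xi$ denote integration in the Gaussian variables. On $\Omega$ we have $\E_\xi J^2\le C$. The Cauchy--Schwarz inequality and the equivalence of Gaussian moments give, on this event,
\[
\E_\xi\big[|b|^2J^{-2}\big]\ge\frac{(\E_\xi|b|)^2}{\E_\xi J^2}\ge c\,\E_\xi|b|^2\ge c\sum_kw_{jk}\Sigma_k.
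\]
Since $hd_k^a\le C$, the tail of the stable law gives $\E[\Sigma_k\1_{\Sigma_k\le1/d_k}]\ge c\,h\,d_k^{a-1}$. Consequently
\[
\E\big[|b|^2J^{-2}\big]\ge c\sum_kw_{jk}\,\E[\Sigma_k\1_\Omega]\ge c\,h\sum_kw_{jk}\,d_k^{a-1}=c\,\theta_j,
\]
which is \eqref{lower}.

\textbf{Step 3: Exchangeability.} We have $W(B)\le CW(\hat B)$. By Lemma \ref{lemupdate}, $|Y(R)|\le K$ implies $|Y(\hat R)|\le K+1$. Set $\hat W:=W(\hat B)\1_{|Y(\hat R)|\le K+1}$, which is invariant under permutations of the indices. From \eqref{enlarge} and \eqref{lower}, we get
\begin{align*}
\E\big[W(B)\Theta(R)\1_{|Y(R)|\le K}\big]&\le\frac CN\,\E\Big[\hat W\sum_{j\ne0}\big(1+\gamma|\hat R_{jj}|^a\big)\hat w_{j0}\Big]\\
&=\frac{C}{N(n+1)}\,\E\Big[\hat W\sum_{j=0}^n\big(1+\gamma|\hat R_{jj}|^a\big)\sum_{k\ne j}\hat w_{jk}\Big].
\end{align*}
The inner sum is at most $N\nu$ by the Ward inequality, and $N^{-1}\sum_j(1+\gamma|\hat R_{jj}|^a)\le C$ whenever $\hat W\neq0$. The right-hand side is thus at most $C\nu\,\E W(\hat B)\le C\nu\,\E W$.
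\end{proof}

\end{document}
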